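# Wall singularity and Knudsen minimum without angular cutoff

Claude

*Autonomous unpublished manuscript*

**Abstract.** Under angular cutoff, the macroscopic quantities of a steady rarefied gas behave like $x\log x$ at distance $x$ from a plane wall, and the flow rate between two plates grows like the logarithm of the Knudsen number. We determine both laws for the linearized Boltzmann equation with an angular singularity of order $2s$, and for the linearized Landau equation, for which $s=1$. This covers the potentials $r^{-1/s}$ for all $0<s\le1$. The wall singularity becomes $x^{1/(1+s)}$, and the coefficient of the logarithm is divided by $1+2s$. The existence of the Knudsen minimum follows. Both laws come from one reflection formula for velocity moments.

**Contents.** 1. Introduction. 2. Estimates on the collision operator. 3. Traces and integrability estimates. 4. Reflection formula. 5. Wall singularity and free molecular limit. 6. Appendix.

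*AMS Subject Classification:* 35Q20, 35R11, 76P05.

## 1. Introduction

Steady flow between two plates is a basic problem of rarefied gas dynamics. Two of its features are caused by molecules that travel almost parallel to the plates.

The first is that macroscopic gradients are unbounded at the wall. The law $x\log x$ was found by Takata–Funagane [20]. It was proved by Chen–Liu–Takata [7] for hard spheres and by Chen–Hsia [6] for cutoff hard potentials.

The second is that the normalized flow rate diverges logarithmically as the Knudsen number tends to infinity. This accounts, in a slab, for the minimum observed by Knudsen [13]. See Cercignani [4] for the BGK model, and Chen–Chen–Liu–Sone [5] and Takata–Funagane [19] for hard spheres.

These works separate the gain and loss terms, which is impossible for forces of infinite range. For such forces, Takata–Hattori [21] studied a mono-speed Lorentz model numerically. They found that the gradient diverges faster than in the cutoff case, and they conjectured a rate, which we understand to be $x^{-1/n}$ for a force $r^{-n}$. To our knowledge, neither a wall law nor an asymptotic formula for the flow rate has been proved without cutoff. This paper proves both for the linearized Boltzmann and Landau equations.

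### 1.1. The scale of grazing velocities

Let $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$ and consider
$$v_1\partial_xf+Lf=S,\qquad 0<x<\ell,\quad v\in\mathbb R^3, \tag{1.1}$$
where $Lf=-\mu^{-1/2}[Q(\mu,\mu^{1/2}f)+Q(\mu^{1/2}f,\mu)]$. The Knudsen number is $1/\ell$. We treat two cases.

**(B)** $Q(g,h)=\iint B(g_*'h'-g_*h)\,d\sigma dv_*$, where $B=|v-v_*|^\gamma b(\theta)$ is symmetrized to $0<\theta\le\pi/2$. We assume
$$0<s<1,\qquad -3<\gamma\le1,\qquad \gamma+2s>-2.$$
We also assume that $\tilde b(\theta):=\sin^{2+2s}(\theta/2)\,b(\theta)$ is bounded below by a positive constant, and that $|\tilde b(\theta)-b_0|\le C\theta$ for some $b_0>0$.

**(L)** $Q(g,h)=\nabla\cdot\int\phi(v-v_*)(g_*\nabla h-h\nabla g_*)\,dv_*$, where $\phi(z)=|z|^\gamma(|z|^2I-z\otimes z)$ and $-3\le\gamma\le1$. Here we put $s=1$.

The potential $r^{-1/s}$ with $0<s<1$ satisfies (B) with $\gamma=1-4s$. The Coulomb potential is (L) with $\gamma=-3$. Throughout the paper,
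$$N=1+2s,\qquad \nu=\frac1{1+s},\qquad \alpha_*=\min\Big\{1,\frac2N\Big\}>\nu .$$

We first give an informal account of the exponents. Near $v_1=0$, the leading part of (1.1) is $v_1\partial_x+a(v)|D_{v_1}|^{2s}$, so $x$ scales like $|v_1|^N$. In a thin slab, free transport therefore fails at $|v_1|\sim\ell^{1/N}$, whereas with cutoff it fails at $|v_1|\sim\ell$. The integral $\int dv_1/|v_1|$, which gives the flow rate, is thus divided by $N$.

The exponent $\nu$ does not follow from scaling. We shall see that the effect of the wall on a moment is described by the Poisson kernel of a plane wedge of opening $\pi(1+s)$. The corner singularity of this wedge is $x^\nu$.

### 1.2. Main results

A *weak solution* of (1.1) is a distributional solution with $f\in L^2(0,\ell;H^s_{\rm loc})$ and $\langle v\rangle^{-n}f\in L^2$ for some $n$. It has traces by Lemma 3.1. For a Schwartz function $\varphi\in\mathcal S(\mathbb R^3)$, set
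$$m_\varphi(x)=\int f(x,v)\varphi(v)\,dv.$$
Density, velocity, temperature and heat flux are of this form. For functions odd in $v_2$, diffuse reflection reduces to
$$f(0,v)=0\ \ (v_1>0),\qquad f(\ell,v)=0\ \ (v_1<0). \tag{1.2}$$
Poiseuille flow is (1.1)–(1.2) with $S=v_2\mu^{1/2}$. Its velocity and normalized flow rate are
$$u=m_{v_2\mu^{1/2}},\qquad M(\ell)=\ell^{-2}\int_0^\ell u\,dx .$$

**Theorem 1.1.** *Assume* (B) *or* (L). *Let $\varphi\in\mathcal S$ and $\nu<\alpha<\alpha_*$.*

**[Singularity at the wall]** *Let $f$ be a weak solution of* (1.1) *with $\langle v\rangle^{-n}S\in L^\infty$ for some $n$. Suppose that $f(0,\cdot)$ agrees with a Schwartz function on $v_1>0$. Then $m_\varphi$ has a continuous representative near $0$, and for some constant $c$,*
$$m_\varphi(x)=m_\varphi(0)+c\,x^{\nu}+O(x^\alpha),\qquad x\to0^+. \tag{1.3}$$

**[Well-posedness of shear flows]** *Let $S\in\mathcal S$ be odd in $v_2$. For every $\ell>0$, problem* (1.1)–(1.2) *has a unique weak solution that is odd in $v_2$. The coefficient $c=c(\ell)$ in* (1.3) *is real analytic in $\ell$, and*
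$$m_\varphi'(x)=\nu c(\ell)\,x^{-s/(1+s)}+O(x^{\alpha-1}),\qquad x\to0^+. \tag{1.4}$$

**[Free molecular limit and Knudsen minimum]** *Suppose also that $S$ and $\varphi$ are even in $v_1$, and put $Z=\int_{\mathbb R^2}(S\varphi)(0,v_2,v_3)\,dv_2dv_3$. There are $\delta>0$ and $C_0\in\mathbb R$ such that, as $\ell\to0$ and uniformly in $0\le\xi\le1$,*
$$\frac{m_\varphi(\ell\xi)}{\ell}=Z\Big(\frac{\log(1/\ell)}{1+2s}+\Psi_s(\xi)\Big)+C_0+O(\ell^\delta),\qquad c(\ell)=\ell^{1-\nu}\big(Zc_s+O(\ell^\delta)\big). \tag{1.5}$$
*The function $\Psi_s\in C([0,1])$ and the constant $c_s>0$ depend only on $s$. In particular, if $Z\ne0$, then $c(\ell)\neq0$ for all but finitely many $\ell$ in each bounded interval.*

*For Poiseuille flow, $M(\ell)\gtrsim\ell$ for all $\ell>0$, and*
$$M(\ell)=\frac{\log(1/\ell)}{(1+2s)\sqrt{2\pi}}+C_1+O(\ell^\delta),\qquad \ell\to0. \tag{1.6}$$
*The function $M$ attains its minimum on $(0,\infty)$.*

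**Remark 1.1.** For a force $r^{-n}$ we have $s=1/(n-1)$, so the rate in (1.4) is $x^{-1/n}$. It is $x^{-1/5}$ for Maxwell molecules and $x^{-1/2}$ in the Coulomb case.

**Remark 1.2.** Thermal transpiration corresponds to $S=-\frac12v_2(|v|^2-5)\mu^{1/2}$. For $\varphi=v_2\mu^{1/2}$ this gives $Z=\frac12(2\pi)^{-1/2}$. Hence the exponent in (1.4) is sharp for this flow as well as for Poiseuille flow.

**Remark 1.3.** We do not exclude isolated Knudsen numbers at which $c(\ell)=0$. The theorem concerns the linearized Boltzmann and Landau equations; we do not treat the Lorentz model of [21].

**Remark 1.4.** For kinetic Fokker–Planck equations, the regularity of $f$ at the grazing set was studied by Hwang–Jang–Velázquez [11], and the sharp result is due to Kim–Weidner [12]. For the model operator $v_1\partial_x+|D_{v_1}|^{2s}$, the half-line exit problem was solved by McKean [15] when $s=1$. For general $s$, Profeta–Simon [16] found the exit distribution and the persistence exponent. Their idea of taking Mellin transforms of the occupation density is used in Lemma 4.2.

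### 1.3. Notations

We write $\langle v\rangle=(1+|v|^2)^{1/2}$ and $|g|_{p,n}=\|\langle v\rangle^ng\|_{L^p(\mathbb R^3)}$. The corresponding norm on $(0,\ell)\times\mathbb R^3$ is $\|\cdot\|_{p,n}$, and both spaces are denoted by $L^p_n$. The spaces $H^{\pm s}_n$ are weighted in the same way. The pairing in $v$ is $\langle\cdot,\cdot\rangle$, and $P$ is the orthogonal projection onto $\operatorname{span}\{1,v_i,|v|^2\}\mu^{1/2}$.

The relation $A\lesssim B$ means $A\le CB$, where $C$ may depend on the kernel and on the fixed exponents and weights. We set $\chi_R(v)=\chi(v/R)$ for $R\ge1$, where $\chi\in C_c^\infty$ is radially nonincreasing and equals $1$ near $0$. The Fourier transform in $x$ is $\hat g(k)=\int e^{-ikx}g\,dx$. Functions on $(0,\ell)$ are extended by zero.

### 1.4. Organization of the paper

Section 2 constructs an approximate solution of $(ikv_1+A)\Phi=\varphi$, where $A$ is the principal part of $L$. Section 3 gives the $L^p$ estimates needed to control the error. The reflection formula is derived in Section 4, and Theorem 1.1 is proved in Section 5. The Appendix verifies the structure of $L$ stated in Proposition 2.1.

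## 2. Estimates on the collision operator

### 2.1. Operator splitting

The operator $L$ is symmetric, commutes with orthogonal changes of $v$, and satisfies $LP=0$. We use the known coercivity estimate
$$\langle Lg,g\rangle\gtrsim|(I-P)g|^2_{H^s_{\gamma/2}}+|(I-P)g|_{2,\gamma/2+s}^2. \tag{2.1}$$
See [2, 9] and [22, Section 4] for (B), and [10] for (L).

**Proposition 2.1.** *One has $L=A+V+L_2$, with the following properties.*

(i) *$V$ is a function with $|V|\lesssim\langle v\rangle^3$. The operator $L_2$ is bounded from $L^p_{-n}$ to $L^p_n$ for all $n$ and all $1\le p\le\infty$.*

(ii) *In case* (L), *$A=-\nabla\cdot\Sigma\nabla$. The matrix $\Sigma$ has polynomially bounded derivatives, and $\langle v\rangle^\gamma I\lesssim\Sigma\lesssim\langle v\rangle^{\gamma+2}I$. In case* (B),
$$Ag(v)=\mathrm{p.v.}\!\int j(v,h)\big(g(v)-g(v+h)\big)\,dh,\qquad j(v,h)=j(v+h,-h)\ge0,$$
*where*
$$|j-j_0|\lesssim\langle v\rangle^C|h|^{-2-2s}\quad(|h|\le1),\qquad j\lesssim\langle v\rangle^Ce^{-|h|^2/8}\quad(|h|\ge1). \tag{2.2}$$
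*The kernel $j_0(v,h)$ is even and homogeneous of degree $-3-2s$ in $h$, and $0\le j_0\lesssim\langle v\rangle^C|h|^{-3-2s}$.*

(iii) *Put $a=\int j_0(v,h)(1-\cos h_1)\,dh$ in case* (B) *and $a=\Sigma_{11}$ in case* (L). *Then $a$ is smooth and even in $v_1$. Moreover, $a$, its derivatives and $1/a$ are polynomially bounded.*

(iv) *Put $\Upsilon(\psi)=\int j\,(\psi(v+h)-\psi(v))^2dh$ in case* (B) *and $\Upsilon(\psi)=2\Sigma\nabla\psi\cdot\nabla\psi$ in case* (L). *If $\omega>0$ and $|\nabla\omega|+|\nabla\psi|\lesssim\omega/\langle v\rangle$, then $\Upsilon(\psi)\lesssim\langle v\rangle^\gamma\omega^2$.*

The proof is given in the Appendix. Using second differences against $j_0$ and first differences against $j-j_0$, we obtain for $0<r\le1$
$$|\nabla^i\psi|\lesssim r^{-i}\langle v\rangle^{-n}\ \ (i\le2)\quad\Longrightarrow\quad|A\psi|\lesssim r^{-2s}\langle v\rangle^{C-n}. \tag{2.3}$$
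The exponent $C$ is independent of $n$. In case (L), (2.3) is immediate.

### 2.2. An approximate resolvent

For $k\neq0$ and $w\in\mathbb R$, define
$$\Theta(k,w)=\int_0^\infty e^{-ikwt-|k|^{2s}t^N/N}dt .$$
Fix $\varphi\in\mathcal S$ and set
$$\Xi_k(w,v)=\frac{\varphi(v)}{a(v)}\Theta\Big(\frac{k}{a(v)},w\Big)=\varphi(v)\int_0^\infty e^{-ikwt-a(v)|k|^{2s}t^N/N}dt,\qquad\Phi_k(v)=\Xi_k(v_1,v).$$
The operator $ikw+a|D_w|^{2s}$ acts on the last integrand as $-\partial_t$. Hence $(ikw+a|D_w|^{2s})\Xi_k=\varphi$, and so
$$(ikv_1+A)\Phi_k=\varphi+R_k,\qquad R_k:=A\Phi_k-a\,(|D_w|^{2s}\Xi_k)(v_1,v). \tag{2.4}$$

**Lemma 2.1.** *Let $1<q\le2$, $n\ge0$ and $\kappa=\min\{1,2s\}$. Let $T_k$ be either $\Phi_k$ or $R_k$. For $|k|\le2$ we have $|T_k|_{q,n}\lesssim|k|^{-2s/N}$. For $\lambda:=|k|^{1/N}\ge1$,*
$$|(k\partial_k)^lT_k|_{q,n}\lesssim\lambda^{-\kappa-1/q}\log(2\lambda),\qquad l=0,1,2. \tag{2.5}$$

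*Proof.* Let $E(y)=\Theta(1,y)$. Rotating the contour by the angle $-\operatorname{sgn}(y)\pi/(4N)$ gives $|E^{(i)}(y)|\lesssim\langle y\rangle^{-1-i}$. We have
$$\Xi_k=\varphi\, a^{-1/N}\lambda^{-2s}E(\pm\lambda a^{-1/N}w),\qquad\pm=\operatorname{sgn}k.$$
By Proposition 2.1(iii), it follows for all $k\ne0$ and all $i,i',l,n'\ge0$ that
$$|\partial_w^i\nabla_v^{i'}(k\partial_k)^l\Xi_k|\lesssim\langle v\rangle^{-n'}\lambda^{i-2s}\langle\lambda w\rangle^{-1}. \tag{2.6}$$
Together with (2.3), this proves the bound for $|k|\le2$.

Now let $\lambda\ge1$ and $\rho=\lambda^{-2s-1/q}$. The map $\Xi_k\mapsto R_k$ is linear and independent of $k$, and we shall only use (2.6). It is therefore enough to treat $l=0$. By (2.6),
$$\big|(\partial_w^i\nabla_v^{i'}\Xi_k)(v_1+\tau,v+h')\big|_{q,n}\lesssim\lambda^i\rho\qquad(\tau\in\mathbb R,\ |h'|\le1). \tag{2.7}$$
This proves (2.5) for $\Phi_k$. In case (L), each term of $R_k$ contains at most one derivative in $w$, so (2.7) applies as well.

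In case (B), the definition of $a$ and the homogeneity of $j_0$ give
$$a\,(|D_w|^{2s}\Xi_k)(v_1,v)=\frac12\int j_0(v,h)\Big(2\Xi_k(v_1,v)-\sum_\pm\Xi_k(v_1\pm h_1,v)\Big)dh .$$
By (2.2) and (2.7), the region $|h|\ge1$ contributes $O(\rho)$ in $L^q_n$, both to this expression and to $A\Phi_k$. The rest of $R_k$ equals
$$\int_{|h|\le1}(j-j_0)\big(\Phi_k(v)-\Phi_k(v+h)\big)dh-\frac12\int_{|h|\le1}j_0\sum_\pm\big(\Xi_k(v_1\pm h_1,v\pm h)-\Xi_k(v_1\pm h_1,v)\big)dh .$$
The first difference has norm $\lesssim\rho\min\{1,\lambda|h|\}$. By Taylor's formula, the sum in the second integral is
$$h\cdot\big[\nabla_v\Xi_k(v_1+h_1,v)-\nabla_v\Xi_k(v_1-h_1,v)\big]$$
plus a term of norm $O(\rho|h|^2)$. Its norm is thus $\lesssim\rho|h|\min\{1,\lambda|h|\}$. Therefore
$$|R_k|_{q,n}\lesssim\rho+\rho\int_{|h|\le1}|h|^{-2-2s}\min\{1,\lambda|h|\}\,dh\lesssim\rho\,\lambda^{2s-\kappa}\log(2\lambda).\qquad\square$$

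For $g=g(x,v)$ and $T\in\{\Phi,R\}$, let $\mathcal T_Tg$ be the inverse Fourier transform of $k\mapsto\int\hat g(k,v)T_k(v)\,dv$.

**Proposition 2.2.** *Let $0<\alpha<\alpha_*$ and $n\ge0$. If $p<\infty$ is large enough in terms of $s$ and $\alpha$, then uniformly in $0<\ell\le1$,*
$$\ell^{-\alpha}\|\mathcal T_Tg\|_{L^\infty(\mathbb R)}+[\mathcal T_Tg]_{C^\alpha(\mathbb R)}\lesssim\|g\|_{p,-n}.$$

*Proof.* Let $q=p/(p-1)$. Since $\alpha_*=(1+\kappa)/N$, for large $p$ we have $1/q\ge\alpha$ and
$$2\epsilon:=\frac{\kappa+1/q}N-\frac1p-\alpha>0.$$
Take a smooth dyadic decomposition in $k$. For $i\ge1$, let $t_i(x,v)$ be the inverse transform of the part of $T_k$ with $|k|\sim2^i$. Two integrations by parts and (2.5) give
$$|t_i(x,\cdot)|_{q,n}+2^{-i}|\partial_xt_i(x,\cdot)|_{q,n}\lesssim i\,2^i\langle2^ix\rangle^{-2}\,2^{-i(\kappa+1/q)/N}.$$
Apply Hölder's inequality on an interval of length $\ell$. The corresponding part $F_i$ of $\mathcal T_Tg$ then satisfies
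$$\|F_i\|_\infty+2^{-i}\|F_i'\|_\infty\lesssim2^{-i(\alpha+\epsilon)}\min\{1,2^i\ell\}^{\alpha}\|g\|_{p,-n}.$$
Since $|k|^{-2s/N}$ is locally integrable, the low frequency part and its derivative are $O(\ell^{1/q}\|g\|_{p,-n})$. Summing over $i$ completes the proof. $\square$

## 3. Traces and integrability estimates

In this section we study
$$v_1\partial_xf+Af=G. \tag{3.1}$$
Weak solutions are defined as for (1.1).

### 3.1. Traces and the chain rule

The next lemma uses the reflection method of Baouendi–Grisvard [3].

**Lemma 3.1.** *A weak solution of* (3.1) *with $G\in L^2(0,\ell;H^{-s}_{\rm loc})$ belongs to $C([0,\ell];L^2_{\rm loc}(|v_1|dv))$. Let $\beta\in C^2$ be convex, with $\beta(0)=\beta'(0)=0$ and $\beta''$ bounded. For $\psi\in C_c^\infty(\mathbb R^3)$ and $0\le x_1<x_2\le\ell$,*
$$\Big[\int v_1\beta(f)\psi\,dv\Big]_{x_1}^{x_2}=\int_{x_1}^{x_2}\langle G-Af,\beta'(f)\psi\rangle\,dx. \tag{3.2}$$

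*Proof.* By Proposition 2.1(ii), $g=\chi_Rf$ satisfies $g\in L^2H^s$ and $v_1\partial_xg\in L^2H^{-s}$. Dilating about $x=\ell/2$ and mollifying in $x$, we approximate $g$ in these norms by elements of $C^\infty([0,\ell];H^s)$. It suffices to bound the traces of such functions.

Displaying only the variable $v_1$, define
$$\Pi_\pm g=1_{\pm v_1>0}\big(g(v_1)-\tfrac45g(-2v_1)-\tfrac15g(-v_1/2)\big),$$
$$\tilde\Pi_\pm g=1_{\pm v_1>0}\,g(v_1)+1_{\pm v_1<0}\big(\tfrac45g(-2v_1)+\tfrac15g(-v_1/2)\big).$$
These operators create no jump at $v_1=0$. They are bounded on $L^2$ and $H^1$, and hence on $H^s$. A change of variables gives $\langle v_1\Pi_\pm g,g_1\rangle=\langle v_1g,\tilde\Pi_\pm g_1\rangle$. Thus
$$\frac d{dx}\langle v_1\Pi_\pm g,\Pi_\pm g\rangle=2\langle v_1\partial_xg,\tilde\Pi_\pm\Pi_\pm g\rangle .$$
This bounds $\Pi_\pm g$ in $C([0,\ell];L^2(|v_1|dv))$. In the norm of $L^2(|v_1|dv)$ we also have
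$$|1_{\pm v_1>0}\,g|\le|\Pi_\pm g|+\tfrac45|1_{\pm v_1<0}\,g|.$$
Adding these two inequalities gives the trace bound.

The chain rule holds for the approximations. It passes to the limit because their images under $\beta'$ converge weakly in $L^2H^s$. $\square$

In case (B), write $f'=f(v+h)$. The symmetry of $j$ gives
$$\langle Af,\beta'(f)\psi\rangle=\int\big(\beta(f)A\psi+\psi D\big)dv,\qquad D=\int j\big[\beta(f')-\beta(f)-\beta'(f)(f'-f)\big]dh\ge0. \tag{3.3}$$
In case (L), the same identity holds with $D=\beta''(f)\Sigma\nabla f\cdot\nabla f$.

### 3.2. Gain of integrability

**Proposition 3.1.** *For $p\ge2$ and $n\ge0$ there is $n'$ with the following property. Let $0<\ell\le1$, and let $f$ be a weak solution of* (3.1), (1.2) *such that $X=\|f\|_{p,-n}$ and $Y=\|G\|_{p,-n}$ are finite. Then, uniformly in $\ell$ and in $0<r\le1$,*
$$\int|v_1|\big(|f(0,v)|^p+|f(\ell,v)|^p\big)\langle v\rangle^{-pn'}dv\lesssim(X+Y)^p, \tag{3.4}$$
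$$\|f\|_{p(1+s/6),-n'}\lesssim X+Y, \tag{3.5}$$
$$\|f\|^p_{p,-n'}\lesssim(r^{2s}+\ell r^{-N})X^p+(r^{2s}+\ell/r)X^{p-1}Y. \tag{3.6}$$

*Proof.* Put $J=X^p+X^{p-1}Y$. For $T>0$, take $\beta''(t)=\min\{|t|,T\}^{p-2}$ and $\eta(t)=\int_0^t\sqrt{\beta''}$. Uniformly in $T$,
$$\beta(t)+\eta(t)^2+|t\beta'(t)|\lesssim|t|^p.$$

*Step 1: Dissipation.* Apply (3.2)–(3.3) on $(0,\ell)$ with $\psi=\chi_R\langle v\rangle^{-2m}$ and $m$ large. The boundary terms are nonnegative by (1.2). Using (2.3) and letting $R\to\infty$, we get
$$\int|v_1|\big(\beta(f(0))+\beta(f(\ell))\big)\langle v\rangle^{-2m}dv+\iint\langle v\rangle^{-2m}D\,dvdx\lesssim J. \tag{3.7}$$
Letting $T\to\infty$ gives (3.4).

Now put $\psi=\chi_R\langle v\rangle^{-m}$. We claim that
$$\langle A(\psi\eta(f)),\psi\eta(f)\rangle\lesssim\int\big(\psi^2D+\Upsilon(\psi)\eta(f)^2\big)dv.$$
In case (L) this is the product rule. In case (B), symmetrization and the Cauchy–Schwarz inequality give
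$$2\int\psi^2D\ge\iint j\min\{\psi,\psi'\}^2(\beta'(f')-\beta'(f))(f'-f)\ge\iint j\min\{\psi,\psi'\}^2(\eta(f')-\eta(f))^2,$$
where $\psi'=\psi(v+h)$. The claim then follows from
$$|\psi'\eta(f')-\psi\eta(f)|\le\min\{\psi,\psi'\}|\eta(f')-\eta(f)|+|\psi'-\psi|\big(|\eta(f)|+|\eta(f')|\big).$$

By (2.1) and Proposition 2.1(i), $|g|^2_{H^s_{\gamma/2}}\lesssim\langle Ag,g\rangle+|g|^2_{2,3}$. Apply this to $g=\psi\eta(f)$, use (3.7) and Proposition 2.1(iv), and let $R,T\to\infty$. We obtain
$$\int_0^\ell|W|^2_{H^s}dx\lesssim J,\qquad W:=\langle v\rangle^{-m-2}|f|^{p/2}. \tag{3.8}$$

*Step 2: A bound uniform in $x$.* Apply (3.2)–(3.3) on $(0,x)$ with $\psi=\tanh(v_1/r)\chi_R\langle v\rangle^{-2m}$. The trace at $0$ and the term containing $D$ are controlled by (3.7). The term containing $A\psi$ is controlled by (2.3). Hence
$$\sup_x\int|v_1|\min\{1,|v_1|/r\}W^2dv\lesssim r^{-2s}X^p+X^{p-1}Y. \tag{3.9}$$

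*Step 3: Interpolation.* By Hölder's inequality and (3.9) with $r=1$,
$$\int W^{1/2}\langle v\rangle^{-3}dv\le\Big(\int\min\{1,v_1^2\}W^2\Big)^{1/4}\Big(\int\min\{1,|v_1|\}^{-2/3}\langle v\rangle^{-4}\Big)^{3/4}\lesssim J^{1/4}.$$
The embedding $H^s\subset L^{6/(3-2s)}$ then gives
$$\int\langle v\rangle^{-2s}W^{2+s/3}dv\lesssim|W|_{H^s}^2\Big(\int W^{1/2}\langle v\rangle^{-3}dv\Big)^{2s/3}\lesssim|W|^2_{H^s}J^{s/6}.$$
Integrating in $x$ proves (3.5).

Finally, translation by $2re_1$ moves the strip $|v_1|<r$ into its complement and changes $W$ by $O(r^s|W|_{H^s})$ in $L^2$. Thus
$$\int W^2dv\lesssim r^{2s}|W|^2_{H^s}+\int_{|v_1|\ge r}W^2dv.$$
Together with (3.8) and (3.9), this proves (3.6). $\square$

## 4. Reflection formula

### 4.1. The Poisson kernel of a wedge

For functions on $(0,\infty)$, define
$$\mathcal Pg(x)=\frac{\nu\sin\pi\nu}\pi\int_0^\infty\frac{(xy)^\nu\,g(y)}{x^{2\nu}-2(xy)^\nu\cos\pi\nu+y^{2\nu}}\,\frac{dy}y .$$
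This operator is positive and commutes with dilations. Recall the classical integral
$$\int_0^\infty\frac{t^{z}\,dt}{1+2t\cos\vartheta+t^2}=\frac{\pi\sin z\vartheta}{\sin\pi z\,\sin\vartheta},\qquad |z|<1,\quad 0<\vartheta<\pi.$$
With $t=(y/x)^\nu$ and $\vartheta=\pi(1-\nu)$, it gives
$$\mathcal P(y^z)=\frac{\sin\pi sz}{\sin\pi(1+s)z}\,x^z\quad(0<|z|<\nu),\qquad\mathcal P1=1-\nu\le\frac12. \tag{4.1}$$

**Lemma 4.1.** *Let $0\le\delta<\nu<\alpha<1$ and $|g(y)-g(0)|\lesssim\min\{y^\alpha,y^\delta\}$. Then*
$$\mathcal Pg(x)=(1-\nu)g(0)+\Lambda(g)x^\nu+O(x^\alpha),\qquad\Lambda(g):=\frac{\nu\sin\pi\nu}\pi\int_0^\infty\frac{g(y)-g(0)}{y^{1+\nu}}\,dy .$$

*Proof.* By (4.1) we may assume $g(0)=0$. The kernel in the definition of $\mathcal P$ differs from $(x/y)^\nu$ by $O(\min\{(x/y)^\nu,(x/y)^{2\nu}\})$. Since $\nu<\alpha<2\nu$, the integral of this error against $y^{\alpha-1}dy$ is $O(x^\alpha)$. $\square$

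Let $p_\tau\ge0$ be the symmetric stable density with $\hat p_\tau=e^{-\tau|k|^{2s}}$, and set
$$K(x,w)=\int_0^\infty p_{t^N/N}(x-wt)\,dt .$$
Then $\hat K(k,w)=\Theta(k,w)$ and $K(-x,-w)=K(x,w)$. The next lemma shows that, for $w<0$, the values of $K$ on $x<0$ determine those on $x>0$ by a rule independent of $w$.

**Lemma 4.2.** *Let $w<0$ and $0<z<1/N$. Then $\int_{\mathbb R}|x|^{z-1}K(x,w)\,dx=C_z|w|^{Nz-1}$, and*
$$K(x,w)=\mathcal P[K(-\,\cdot\,,w)](x)\qquad\text{for a.e. }x>0. \tag{4.2}$$

*Proof.* For $k>0$ and $\operatorname{Im}w\le0$, a direct estimate and one integration by parts in $t$ give
$$|\Theta(k,w)|\lesssim\min\{k^{-2s/N},|kw|^{-1}\}.$$
The same bound holds if $t$ is restricted to an interval. Consequently
$$\mathcal J(w)=\int_0^\infty k^{-z}\Theta(k,w)\,dk$$
is holomorphic in $\operatorname{Im}w<0$ and continuous up to $\mathbb R\setminus\{0\}$.

For $\tau>0$ we have $\Theta(k,\tau w)=\tau^{2s}\Theta(\tau^Nk,w)$. Hence $\mathcal J$ is homogeneous of degree $Nz-1$, and
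$$\mathcal J(w)=\mathcal J(-i)(iw)^{Nz-1},\qquad \mathcal J(-i)>0.$$

We use the formula $\int_0^\infty x^{z-1}e^{\pm ikx}dx=\Gamma(z)k^{-z}e^{\pm i\pi z/2}$ for $k>0$. Apply Parseval's identity with $t$ restricted to a compact subinterval of $(0,\infty)$, and remove the restriction by monotone and dominated convergence. For $w<0$, this gives
$$\int_0^\infty x^{z-1}K(\pm x,w)\,dx=\frac{\Gamma(z)}\pi\operatorname{Re}\big(e^{\pm i\pi z/2}\mathcal J(w)\big)=\frac{\Gamma(z)\mathcal J(-i)}\pi|w|^{Nz-1}\sin\frac{\pi(N\mp1)z}2 .$$
The first assertion follows.

The ratio of the two integrals is the multiplier in (4.1), which is even in $z$. By Tonelli's theorem, the two sides of (4.2) have the same Mellin transform on $(0,1/N)$. They therefore agree almost everywhere. $\square$

### 4.2. Representation of the moments

**Proposition 4.1.** *Let $f$ and $G$ be as in Proposition 3.1, with $p$ as in Proposition 2.2. Then*
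$$m_\varphi=F-U_0-U_\ell\quad\text{a.e. on }\mathbb R,\qquad F:=\mathcal T_\Phi G-\mathcal T_Rf, \tag{4.3}$$
*where*
$$U_0(x)=\int_{v_1<0}K(a(v)x,v_1)\,|v_1|f(0,v)\varphi\,dv,\qquad U_\ell(x)=\int_{v_1>0}K(a(v)(x-\ell),v_1)\,v_1f(\ell,v)\varphi\,dv.$$
*Moreover, $\int|x|^{z-1}|U_0|\,dx<\infty$ for $0<z<1/N$, and*
$$U_0(x)=\mathcal P[U_0(-\,\cdot\,)](x)\qquad\text{for a.e. }x>0. \tag{4.4}$$

*Proof.* By (3.4) and Hölder's inequality,
$$\int a^{-z}|v_1|^{Nz}|f(0,v)\varphi|\,dv<\infty.$$
Lemma 4.2 and Fubini's theorem now give the integrability of $U_0$. They also give (4.4), because $\mathcal P$ commutes with the dilation by $a(v)$. The integrability of $U_\ell$ follows in the same way.

The zero extension of $f$ satisfies
$$(ikv_1+A)\hat f=\hat G+v_1f(0)-e^{-ik\ell}v_1f(\ell).$$
Pair this identity with $\Phi_k$, and use (2.4) and (1.2). The result is the Fourier transform of (4.3) for $k\ne0$. Each of the transforms is a locally integrable function, of size $O(|k|^{-2s/N})$ near $0$. Thus (4.3) holds. $\square$

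## 5. Wall singularity and free molecular limit

We prove the three parts of Theorem 1.1 in order.

### 5.1. Singularity at the wall

Subtracting the Schwartz function, we may assume that the incoming trace at $x=0$ vanishes. We may also assume $\ell\le1$. Let $\zeta(x)$ be a smooth cutoff that equals $1$ near $0$ and vanishes near $\ell$. Then $\zeta f$ solves (3.1), (1.2) with
$$G=\zeta\big(S-(V+L_2)f\big)+v_1\zeta'f .$$

Start from $p=2$ and apply (3.5) finitely many times, shrinking the cutoff each time. For any $p<\infty$ we obtain a cutoff $\zeta$ and a weight $n'$ such that
$$\|\zeta f\|_{p,-n'}+\|G\|_{p,-n'}\lesssim\|f\|_{2,-n}+\|S\|_{\infty,-n}.$$

Apply Proposition 4.1 to $\zeta f$. Here $U_\ell=0$, and $F$ is bounded and $\alpha$-Hölder continuous by Proposition 2.2. The moment vanishes on $x<0$, so $U_0=F$ there. By (4.4), for small $x>0$,
$$m_\varphi(x)=F(x)-\mathcal P[F(-\,\cdot\,)](x).$$
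Lemma 4.1 gives (1.3) with $c=-\Lambda(F(-\,\cdot\,))$. The coefficient $c=c[f]$ is linear in $f$, and for zero incoming data
$$|c[f]|\lesssim_\ell\|f\|_{2,-n}+\|S\|_{\infty,-n}. \tag{5.1}$$
This proves the first part. $\square$

### 5.2. Well-posedness and dependence on the width

Let $\mathcal E=\bigcap_nL^2(0,\ell;H^s_n)$, and put
$$\|f\|_{\mathcal E}^2=\int_0^\ell\big(\langle Lf,f\rangle+|Pf|_{2,0}^2\big)dx,\qquad\|S\|_*=\sup_{g\in\mathcal E,\ \|g\|_{\mathcal E}\le1}\int_0^\ell\langle S,g\rangle\,dx .$$
By (2.1), $\|\cdot\|_{\mathcal E}$ dominates the norm of $L^2H^s_{\gamma/2}$.

**Proposition 5.1.** *Let $S\in\bigcap_nL^2(0,\ell;H^{-s}_n)$ be odd in $v_2$. Then* (1.1)–(1.2) *has a unique weak solution $f=\mathcal GS$ that is odd in $v_2$. It belongs to $\mathcal E$ and satisfies*
$$\int_0^\ell\langle Lf,f\rangle dx\le\int_0^\ell\langle S,f\rangle dx,\qquad\|f\|_{\mathcal E}\le C_\ell\|S\|_*. \tag{5.2}$$
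*The constant $C_\ell$ is bounded for $\ell\le1$.*

*Proof.* We first estimate an arbitrary odd weak solution, with $L$ replaced by $L+\epsilon$ and $0\le\epsilon\le1$.

*Step 1: Decay in velocity.* Choose $n_0\ge0$ with $f\in L^2_{2-n_0}$. For $n\ge0$ and $0<\tau\le1$, put
$$\omega=\langle v\rangle^n\langle\tau v\rangle^{-n-n_0},\qquad\psi=\chi_R\omega.$$
We have
$$\langle Af,\psi^2f\rangle\ge\langle A(\psi f),\psi f\rangle-\frac12\int\Upsilon(\psi)f^2dv .$$
In case (L) this is an identity. In case (B) it follows from
$$(f'-f)(\psi'^2f'-\psi^2f)=(\psi'f'-\psi f)^2-(\psi'-\psi)^2ff'.$$
Apply (3.2) with $\beta(t)=t^2/2$ and the weight $\psi^2$. By (2.1) and Proposition 2.1(i), (iv),
$$\|\psi f\|^2_{L^2H^s_{\gamma/2}}+\|\psi f\|^2_{2,\gamma/2+s}\lesssim\|\omega f\|^2_{2,\gamma/2}+\|f\|^2_{2,-n_0}+\|S\|^2_{L^2H^{-s}_{n+2}},$$
uniformly in $R$ and $\tau$. Let $R\to\infty$. For large $|v|$, the first term on the right is absorbed by the second term on the left. Letting $\tau\to0$ gives $f\in\mathcal E$.

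We may now take the weight $1$ in (3.2), which yields
$$\mathcal D:=\int_0^\ell\langle Lf,f\rangle dx+\frac12\int|v_1|\big(f(0)^2+f(\ell)^2\big)dv\le\int_0^\ell\langle S,f\rangle dx .$$

*Step 2: The macroscopic part.* Oddness gives $Pf=u(x)v_2\mu^{1/2}$. Test the equation with $\bar u(x)v_1v_2\mu^{1/2}$, where $\bar u=\int_0^xu$. We get
$$\int_0^\ell u\langle f,v_1^2v_2\mu^{1/2}\rangle dx=\bar u(\ell)\langle f(\ell),v_1^2v_2\mu^{1/2}\rangle+\int_0^\ell\bar u\,\langle(L+\epsilon)f-S,v_1v_2\mu^{1/2}\rangle dx .$$
By (2.1), the left side is $\|u\|_{L^2}^2+O(\mathcal D^{1/2}\|u\|_{L^2})$. Since $P(v_1v_2\mu^{1/2})=0$, the right side is at most $C_\ell(\mathcal D^{1/2}+\|S\|_*)\|u\|_{L^2}$. Together with $\mathcal D\le\|S\|_*\|f\|_{\mathcal E}$, this proves (5.2) uniformly in $\epsilon$. Uniqueness follows.

*Step 3: Existence.* We use Lions' lemma [14]. It states that if a bilinear form on a Hilbert space times a subspace is continuous in its first argument and coercive on the subspace, then it represents every continuous functional on the subspace.

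For $\epsilon>0$, take the space $L^2(0,\ell;H^s_{\gamma/2}\cap L^2)$ and the form
$$\iint f\,(-v_1\partial_x+L+\epsilon)\psi\,dvdx.$$
The subspace consists of the functions $\psi\in C_c^\infty([0,\ell]\times\mathbb R^3)$ that vanish on the outgoing boundary. The form is coercive on it by (2.1). We obtain a weak solution, which satisfies (1.2) by Lemma 3.1. Take its odd part and let $\epsilon\to0$ in this weak formulation, using (5.2). $\square$

*Proof of Theorem 1.1 (well-posedness of shear flows).* Let $f_\ell$ be the solution for $S\in\mathcal S$ and width $\ell$. Given a function $\zeta(x)$ with $|\zeta|\le1$ and a small real $t$, put
$$x_t(x)=\int_0^x(1+t\zeta),\qquad f^t(x,v)=f_{x_t(\ell)}(x_t(x),v).$$
Then $f^t=\mathcal GS+t\,\mathcal G(\zeta S-\zeta Lf^t)$. Since $\|\zeta Lg\|_*\le\|g\|_{\mathcal E}$, iteration gives
$$f^t=\sum_{i\ge0}t^ig_i,\qquad\|g_i\|_{\mathcal E}\le C^{i+1}, \tag{5.3}$$
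where $g_0=f_\ell$, $g_1=\mathcal G(\zeta S-\zeta Lg_0)$, and $g_{i+1}=-\mathcal G(\zeta Lg_i)$ for $i\ge1$.

First take $\zeta=1_{(\ell/2,\ell)}$. On $(0,\ell/2)$, the functions $g_i$ with $i\ge1$ and the remainders of (5.3) solve (1.1) with zero source. Applying (5.1) on that interval, we obtain the convergent series
$$c(\ell+t\ell/2)=\sum_it^ic[g_i].$$
Hence $c$ is analytic. Integrating (5.3) against $(1+t\zeta)v_2\mu^{1/2}$ shows that $M$ is analytic too.

Next take $\zeta=1_{(0,\ell/2)}-1_{(\ell/2,\ell)}$, so that the width is unchanged. By (5.3), the map $t\mapsto m_\varphi((1+t)\,\cdot\,)$ is analytic with values in $L^2(0,\ell/2)$. Thus $x^i\partial_x^im_\varphi\in L^2(0,\ell/2)$ for every $i$.

Let $e$ be the remainder in (1.3), and fix $\alpha<\alpha'<\alpha_*$. For small $r$,
$$\|e(r\,\cdot)\|_{L^2(1,2)}\lesssim r^{\alpha'},\qquad\|e(r\,\cdot)\|_{H^i(1,2)}\lesssim r^{-1/2}.$$
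Interpolation with $i$ large gives $\|e(r\,\cdot)\|_{H^2(1,2)}\lesssim r^\alpha$. Hence $e'(x)=O(x^{\alpha-1})$, which is (1.4). $\square$

### 5.3. Asymptotic formula for the free molecular limit

The interaction of the two walls will be described by the equation
$$g(y)+\mathcal Pg(1+y)=d(y),\qquad y>0. \tag{5.4}$$
Let $\delta>0$ be so small that the multiplier in (4.1) at $z=\delta$ is at most $3/5$. Then
$$\mathcal P(2+y^\delta)(1+y)\le1+\tfrac35(1+y^\delta)\le\tfrac45(2+y^\delta).$$
Hence (5.4) is uniquely and boundedly solvable in the norm $\sup|g|/(2+y^\delta)$. For $d=1$ the solution is $1/(2-\nu)$.

**Lemma 5.1.** *Let $I(\xi)=-\int_0^1\log|\xi-\xi'|\,d\xi'$, and let $g_s$ solve* (5.4) *with $d(y)=I(-y)$. Then $g_s$ satisfies the hypothesis of Lemma 4.1, and $c_s:=-\Lambda(g_s)>0$.*

*Proof.* Consider the equation
$$H(y)=y\log(1+1/y)-\frac y{1+y}\mathcal PH(1+y).$$
We have $\frac y{1+y}\le y\log(1+1/y)\le1$ and $\mathcal P1\le\frac12$. The right side is therefore a contraction on the continuous functions with values in $[0,1]$. Its fixed point satisfies
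$$\frac y{2(1+y)}\le H(y)\le y\log(1+1/y).$$

Put $g(y)=-\int_0^yH(t)\,dt/t$. Since $y\partial_y$ commutes with $\mathcal P$, the function $g(y)+\mathcal Pg(1+y)-I(-y)$ has zero derivative. So $g_s-g$ is constant.

The function $g$ is strictly decreasing. It is $O(y\log(1/y))$ at $0$ and $O(\log y)$ at infinity. Both claims follow. $\square$

*Proof of Theorem 1.1 (free molecular limit and Knudsen minimum).* In Steps 1–3 we take $\ell\le1$. We write $G=S-(V+L_2)f$.

*Step 1: Smallness of the solution.* Fix $p<\infty$ and a small $\epsilon>0$. By (5.2) and repeated use of (3.5), we have $\|f\|_{p,-n}\lesssim1$ for some $n$, uniformly in $\ell$.

Apply (3.6) with $r^N=\ell^{1-\epsilon}$. We have $\|G\|_{p,-n-3}\lesssim1+\|f\|_{p,-n}$ and $\ell/r\le r^{2s}\le\ell^\epsilon$. Young's inequality gives
$$\|f\|_{p,-n'}\lesssim\ell^{\epsilon/p}\|f\|_{p,-n}+\ell^{-\epsilon}r^{2s}.$$
After finitely many iterations we obtain, for some $n''$,
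$$\|f\|_{p,-n''}\lesssim\ell^{2s/N-2\epsilon}. \tag{5.5}$$

*Step 2: Expansion of $F$.* In (4.3), write
$$F=1_{(0,\ell)}*\Omega+F_1,\qquad\hat\Omega(k)=\int S\,\Phi_k\,dv,\qquad F_1=-\mathcal T_\Phi(V+L_2)f-\mathcal T_Rf .$$
Note that $\alpha_*+2s/N>1$. Take $\alpha$ close to $\alpha_*$, then $p$ large, and $\epsilon,\delta$ small. By Proposition 2.2 and (5.5), the function $\xi\mapsto F_1(\ell\xi)/\ell$ is $O(\ell^\delta)$ in both the supremum norm and the $C^\alpha$ seminorm.

Next, with $\pm=\operatorname{sgn}k$,
$$\hat\Omega(k)=\frac1{|k|}\int_0^\infty\!\!\int S\varphi\;e^{\mp iv_1\tau}\,e^{-a(v)\tau^N/(N|k|)}\,dv\,d\tau .$$
If the last exponential is replaced by $1$, the result is $\pi Z/|k|$, because $S\varphi$ is even in $v_1$.

For $t\ge0$, the function $e^{-a(v)t}-1$ and its first five derivatives in $v_1$ are $O(t\langle v\rangle^C)$. After five integrations by parts in $v_1$, the error of the replacement is bounded by
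$$Ck^{-2}\int_0^\infty\tau^N\langle\tau\rangle^{-5}d\tau\lesssim k^{-2}.$$
The transform of $\log(\langle x\rangle/|x|)$ is $\pi(1-e^{-|k|})/|k|$, and $\hat\Omega$ is locally integrable. Therefore
$$\Omega=Z\log(\langle x\rangle/|x|)+\Omega_1,$$
where $\Omega_1$ is bounded, $\alpha$-Hölder continuous and independent of $\ell$.

Combining these facts gives
$$\frac{F(\ell\xi)}\ell=Z\log\frac1\ell+\Omega_1(0)+ZI(\xi)+e(\xi), \tag{5.6}$$
where
$$|e(0)|\lesssim\ell^\delta,\qquad|e(\xi)-e(0)|\lesssim\ell^\delta\min\{|\xi|^\alpha,|\xi|^\delta\}.$$

*Step 3: The two walls.* Uniqueness gives $f(\ell-x,-v_1,v_2,v_3)=f(x,v)$, so $U_\ell(x)=U_0(\ell-x)$. Put $g(y)=U_0(-\ell y)/\ell$.

Since $m_\varphi=0$ on $x<0$, (4.3) and (4.4) show that $g$ solves (5.4) with $d(y)=F(-\ell y)/\ell$. Inside the slab they give
$$\frac{m_\varphi(\ell\xi)}\ell=\frac{F(\ell\xi)}\ell-\mathcal Pg(\xi)-\mathcal Pg(1-\xi). \tag{5.7}$$
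For $0<z<1/N$ we have $|\mathcal Pg(x)|\lesssim x^{-z}\int y^{z-1}|g|\,dy$, and the integral is finite by Proposition 4.1. Equation (5.4) then shows that $g$ is bounded. By (5.6) and the uniqueness for (5.4),
$$g=\frac{Z\log(1/\ell)+\Omega_1(0)}{2-\nu}+Zg_s+g_e,\qquad|g_e|\lesssim\ell^\delta(1+y^\delta),$$
where $g_e(y)=e(-y)-\mathcal Pg_e(1+y)$.

The function $\mathcal Pg_e$ is $O(\ell^\delta)$ on $(0,2]$, and its Lipschitz constant on $[\frac12,2]$ is $O(\ell^\delta)$. Hence
$$|g_e(y)-g_e(0)|\lesssim\ell^\delta\min\{y^\alpha,y^\delta\},\qquad\Lambda(g_e)=O(\ell^\delta).$$

Insert the formula for $g$ into (5.7), and note that
$$1-\frac{2(1-\nu)}{2-\nu}=\frac1{1+2s}.$$
This proves the first formula in (1.5), with
$$\Psi_s(\xi)=I(\xi)-\mathcal Pg_s(\xi)-\mathcal Pg_s(1-\xi),\qquad C_0=\frac{\Omega_1(0)}{1+2s}.$$
By Lemma 4.1, the coefficient of $\xi^\nu$ in (5.7) is $-\Lambda(g)=Zc_s+O(\ell^\delta)$. This is the second formula in (1.5).

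If $Z\neq0$, the analytic function $c$ has no zeros near $\ell=0$. It therefore has finitely many zeros in each bounded interval.

*Step 4: The minimum.* For Poiseuille flow, $Z=(2\pi)^{-1/2}$. Integrating (1.5) in $\xi$ gives (1.6).

For arbitrary $\ell>0$, test (1.1) with $x(\ell-x)v_2\mu^{1/2}$. By (2.1) and the first inequality in (5.2),
$$\frac{\ell^3}6=-\int_0^\ell(\ell-2x)\langle f,v_1v_2\mu^{1/2}\rangle dx\lesssim\ell^{3/2}\Big(\int_0^\ell\langle Lf,f\rangle dx\Big)^{1/2}\le\ell^{5/2}M(\ell)^{1/2}.$$
Thus $M(\ell)\gtrsim\ell$. The continuous function $M$ tends to infinity at both ends of $(0,\infty)$, so it attains its minimum. This completes the proof of Theorem 1.1. $\square$

## 6. Appendix

*Proof of Proposition 2.1.* In both cases we set $L_2f=-\mu^{-1/2}Q(\mu^{1/2}f,\mu)$.

*The Landau operator.* Put $\Sigma=\phi*\mu$. The bounds on $\Sigma$ are standard; see [10]. Direct computation gives
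$$V=\tfrac14\Sigma v\cdot v-\tfrac12\nabla\cdot(\Sigma v),\qquad Q(g,\mu)=(\phi*g):\nabla^2\mu-(\partial_{ij}\phi_{ij}*g)\mu .$$
Here $\Sigma v$ is parallel to $v$, and $\Sigma v\cdot v$ and $\nabla\cdot(\Sigma v)$ are $O(\langle v\rangle^{\gamma+2})$. The distribution $\partial_{ij}\phi_{ij}$ is a multiple of $|z|^\gamma$, or of the Dirac mass if $\gamma=-3$. Assertions (i)–(iv) follow.

For the Boltzmann operator, the identities below are first written with $b$ restricted to $\theta>\epsilon$. All bounds are uniform in $\epsilon$.

*The principal part.* We have $-\mu^{-1/2}Q(\mu,\mu^{1/2}f)=Af+Vf$, with
$$Af=\iint B(\mu_*\mu_*')^{1/2}(f-f')\,d\sigma dv_*,\qquad V=\iint B\mu_*^{1/2}\big(\mu_*^{1/2}-\mu_*'^{1/2}\big)d\sigma dv_* .$$
Taylor's formula and azimuthal symmetry give
$$|V|\lesssim\int\big(|v-v_*|^{\gamma+1}+|v-v_*|^{\gamma+2}\big)\mu_*^{1/2}dv_*\lesssim\langle v\rangle^3.$$

We use Carleman's variables $v'=v+h$ and $v_*'=v+w$, with $w\perp h$; see [17]. With $r^2=|h|^2+|w|^2$, we have $\sin(\theta/2)=|h|/r$ and $d\sigma dv_*=4\,dw\,dh/(r|h|)$. Put $d=\gamma+1+2s>-1$. The kernel of $A$ is
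$$j(v,h)=\frac{4e^{-|h|^2/8}}{|h|^{3+2s}}\int_{w\perp h,\ |w|\ge|h|}r^d\,\tilde b(\theta)\,\mu(v+w+h/2)\,dw .$$
Its symmetry and the bound for $|h|\ge1$ follow from this formula. Define
$$j_0(v,h)=\frac{4b_0}{|h|^{3+2s}}\int_{w\perp h}|w|^d\mu(v+w)\,dw .$$

Let $|h|\le1$. On $|w|\ge|h|$ we have $|r^d\tilde b-b_0|w|^d|\lesssim|h||w|^{d-1}$, and $|w|^{d-1}$ is locally integrable in the plane. The disc $|w|<|h|$ contributes $O(|h|^{d+2})=O(|h|)$. The shift by $h/2$ and the factor $e^{-|h|^2/8}$ contribute $O(\langle v\rangle^C|h|)$. This proves (2.2).

By homogeneity, $a(v)$ is a positive multiple of $\int_{\mathbb S^2}j_0(v,e)|e_1|^{2s}de$. It is even in $v_1$. Its derivatives fall on $\mu$ and are polynomially bounded.

For the lower bound, consider the unit vectors $e$ with $|v\cdot e|\le1$ and $|e_1|\ge1/(2\langle v\rangle)$. They form a set of measure $\gtrsim\langle v\rangle^{-1}$, on which $j_0(v,e)\gtrsim\langle v\rangle^{-1}$. This proves (iii).

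The hypothesis of (iv) implies
$$|\psi(v+h)-\psi(v)|\lesssim\omega(v)\langle v\rangle^{-1}|h|e^{C|h|}.$$
Since $(\mu_*\mu_*')^{1/4}\lesssim e^{-|h|^2/16}$, we obtain
$$\Upsilon(\psi)\lesssim\omega^2\langle v\rangle^{-2}\iint B|v'-v|^2\mu_*^{1/4}d\sigma dv_*\lesssim\langle v\rangle^\gamma\omega^2 .$$

*The operator $L_2$.* We follow the cancellation argument of [2] and [22, Section 2]. Put
$$T(h)=\mu^{1/2}(v'-h)\,\mu^{1/2}(v_*-h).$$
The exchange of pre- and post-collisional variables gives
$$\langle L_2f,g\rangle=\iiint B\,(\mu^{1/2}f)_*\big(\mu^{1/2}g-(\mu^{1/2}g)'\big)-\iiint Bf_*g'\big(T(v'-v)-T(0)\big).$$

The cancellation lemma [1] states that, for fixed $v_*$,
$$\iint B(\psi'-\psi)\,d\sigma dv=C_b\int|v-v_*|^\gamma\psi\,dv,$$
with a finite constant $C_b$. This controls the first term.

In the second term, the linear part of $T$ contributes nothing, because $\iint B\,(v'-v)\psi(v')\,d\sigma dv=0$ by azimuthal symmetry. Consider $h$ on the segment from $0$ to $v'-v$. Since $\theta\le\pi/2$,
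$$|h|\le|v'-v_*|\le|v'-h|+|v_*-h|.$$
It follows that $|\nabla^2T(h)|\lesssim e^{-c(|v'|^2+|v_*|^2)}$ for some $c>0$. The quadratic remainder carries the factor $\theta^2|v-v_*|^2$, and the change of variable $v\mapsto v'$ has Jacobian comparable to $1$; see [1, 18]. Altogether, with a smaller $c$,
$$|\langle L_2f,g\rangle|\lesssim\iint|v-v_*|^\gamma e^{-c(|v|^2+|v_*|^2)}|f_*||g|\,dv\,dv_* .$$
Since $\gamma>-3$, Schur's test proves (i). $\square$
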